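\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\def \HH {{\mathcal H}}
\def \KK {{\mathcal K}}
\def \BB {{\mathcal B}}
\def \VV {{\mathcal V}}
\def \EE {{\mathcal E}}
\def \NN {{\mathcal N}}
\def \RR {{\mathcal R}}
\def \Cat {{\mathcal C}}
\def \gA {{\mathfrak A}}
\def \gB {{\mathfrak B}}
\def \gS {{\mathfrak S}}
\def \CC {{\mathbb C}}
\def \ZZ {{\mathbb Z}}
\def \Rep {\mathrm{Rep}\,}
\def \Ad {\mathrm{Ad}\,}
\def \id {{\mathrm{id}}}
\def \eps {\varepsilon}
\def \QED {\hspace*{\fill}Q.E.D.\medskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1:} {\sl #2}\medskip}
\newcommand{\proof}{\noindent{\it Proof:} }

\title{\bf How to add a bulk to a chiral CFT \\[2mm]
\large -- a gapped spin system for every completely rational net}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every completely rational conformal net gives rise to a gapped Hamiltonian
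on the square lattice, with finite-dimensional spins and a translation
invariant four-spin interaction, whose anyons form the braided category of
DHR sectors of the net.
\end{abstract}

\section{Introduction}

In \cite{LR}, Longo and Rehren recovered a two-dimensional conformal theory
from a chiral net $A$ living on a boundary. Let $K\subset L$ be intervals of
the boundary, and $I$, $J$ the components of $L\setminus K$. In the simplest
case, the bulk observables in the double cone $O=I\times J$ form the algebra
\begin{equation}\label{bplus}
B_+(O)=A(K)'\cap A(L)\;\supset\;A(I)\vee A(J).
\end{equation}
It contains operators that create opposite charges in $I$ and in $J$. The
boundary is removed by means of the split property \cite{DL} for the pair
$I,J$.

A chiral theory is expected to be a boundary also in a second sense
\cite{Wi,MR,Ki}. It should be the edge of a gapped two-dimensional medium,
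whose particles (anyons) have the fusion rules and the braid statistics of
its superselection sectors. Both sides of this correspondence have an
operator algebraic meaning. The DHR sectors \cite{FRS} of a completely
rational net form a modular tensor category \cite{KLM}. The anyons of a spin
system are its sectors localizable in cones \cite{BF,N}, and they form a
braided tensor category when Haag duality holds approximately \cite{O}.

The problem is to show that the medium exists. Drinfeld centers are realized
by the commuting projector models of Levin and Wen \cite{LW}, whose sectors
are studied in \cite{BK,KO}. Some further categories occur in models that
reduce to free fermions \cite{Ki}. To our knowledge, the existence of a
gapped spin Hamiltonian has remained open for the other chiral theories,
including the semion of Kalmeyer and Laughlin \cite{KL}, the Fibonacci
anyon, and $SU(2)_k$ for $k\geq3$. The closest work is that of Sopenko
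\cite{S1}. From unitary rational vertex operator algebras he constructs
exponentially clustering lattice states with infinite-dimensional sites, as
candidates for these phases.

\medskip

We solve the problem for every completely rational conformal net $A$. We
construct an integer $d$ and an operator $h$ on $(\CC^d)^{\otimes4}$ such
that the sum of the translates of $h$ over the plaquettes of $\ZZ^2$ has the
following properties (Theorems 2 and 3). On every large torus, it has one
almost degenerate ground state for each irreducible sector of $A$, below a
gap of at least $1/4$. On the plane, it has a unique translation invariant
ground state $\varphi$, which is gapped and satisfies approximate Haag
duality. The category of all cone-localizable sectors of $\varphi$ is
\begin{equation}\label{main}
\Cat(\pi_\varphi)\simeq\Rep A
\end{equation}
as a braided C* tensor category.

\medskip

The starting point is to apply the split isomorphism $\VV$ to the other pair
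of intervals in (\ref{bplus}), namely $K$ and the complement $L'$ of $L$ in
the circle. Taking commutants, one finds
\begin{equation}\label{split}
\VV\,B_+(O)\,\VV^*=A(K')\otimes A(L).
\end{equation}
The right hand side acts on two independent copies of the vacuum Hilbert
space. We regard the copies as neighboring lattice sites, and $I$, $J$ as
the two sides of a band joining them. If this is done for every edge of the
lattice, each plaquette is surrounded by a new circle on which $A$ acts. The
vacuum projections of these circles commute, and they define a first
Hamiltonian. This will be done in Sect.~3, after an example in Sect.~2. In
Sect.~4 we show that the boundary net of this model on a halfplane is $A$
itself, and determine the sectors in the bulk.

It may seem that such a model cannot exist, since commuting interactions are
known not to produce chiral transport \cite{Ki,KF}. These obstructions
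concern finitely many states per site (compare \cite{DW}), whereas our sites
are infinite-dimensional. The second step is therefore to cut them down to
finite dimension, at the price of commutativity. The cutoff is not a small
perturbation in norm. In Sect.~5 we show that it is a small perturbation of
another gapped Hamiltonian with the same ground states, and that the
perturbed ground states lie {\em exactly} in the finite-dimensional
subspaces. Sect.~6 transfers the sectors to the resulting spin system.

\medskip

Several ingredients are due to others. Networks of edge modes are familiar
in physics \cite{CC,TK}. The Hilbert spaces of our finite networks are
versions of those which Bartels, Douglas and Henriques attach to surfaces
\cite{BDH1,BDH2}. For lattice states made from nets without sectors, compare
\cite{S2}. Boundary algebras of commuting projector models were introduced
in \cite{JNPW}, and the stability estimate in Sect.~5 follows the method of
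\cite{BHM,MZ}. Two appendices contain auxiliary proofs.

\section{Example}

We describe the outcome for the $SU(2)$ current net at level 1. The
statements of this section are special cases of later results and are not
used in the proofs.

This net has two sectors, the vacuum and a sector of dimension one with
statistics phase $i$. The algebra (\ref{bplus}) is generated by
$A(I)\vee A(J)$ and one unitary $\psi$, a Weyl operator whose test function
steps up in $J$ and down in $I$ \cite[Sect.~2]{LR}. Draw the circle as the
boundary of a dumbbell, with ends $K$, $L'$ and with $I$, $J$ as the sides of
the bar. By (\ref{split}), $\psi$ becomes an operator $\psi_e$ on the two
sites of an edge $e$.

The circle around a plaquette consists of four such sides and four arcs at
the corners. It carries a charge in $\ZZ_2$, and $\psi_e$ changes the
charges of the two plaquettes adjacent to $e$. A product of operators
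$\psi_e$ along a path of the dual lattice changes the charges only at the
two ends. Sending one end to infinity gives the only nontrivial irreducible
sector of the lattice model, the semion. On a torus there are two ground
states.

Both facts survive the cutoff to finite spins. The category has global
dimension 2, whereas nontrivial Drinfeld centers and the categories obtained
from free fermions in \cite{Ki} have global dimension at least 4. So this
example is already outside the two classes mentioned above.

\section{The network of bands}

Let $A$ be a nontrivial local diffeomorphism covariant net on $S^1$, with
vacuum Hilbert space $\HH_0$. We assume that it is completely rational,
i.e., split, strongly additive and of finite $\mu$-index. Intervals are
compact, Hilbert spaces are separable, and representations are locally
normal. Tensor products of von Neumann algebras are spatial.

The algebras $A(I)$ are type III factors and satisfy Haag duality. There are
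finitely many irreducible representations $\HH_\lambda$, say $n$, and every
representation is a direct sum of these \cite{KLM}. We write $\Rep A$ for
the braided category of DHR endomorphisms, with countable direct sums
included.

By diffeomorphism covariance, $A(I)$ is defined for every oriented smooth
interval, and $\HH_\lambda(S)$ for every oriented smooth circle $S$. We take
two facts from \cite[Sects.~1 and 3, in particular Lemma 1.9 and
Thm.~3.23]{BDH1}. The second rests on \cite{KLM}.

\begin{itemize}
\item[(G)] Let the interiors of some intervals cover a circle. Normal
actions of their algebras which agree on common subintervals, and commute on
subintervals with disjoint interiors, extend uniquely to a representation of
$A$ on the circle.
\item[(F)] Glue two discs along one boundary interval. The Connes fusion of
their vacuum representations over the algebra of this interval is the vacuum
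representation on the new boundary. If the discs are glued along two
disjoint intervals to form an annulus, the fusion is
$\bigoplus_\lambda\HH_\lambda\otimes\HH_{\bar\lambda}$ as a representation
on the two boundary circles.
\end{itemize}

Place a small disc with boundary $S_x$ at each vertex $x\in\ZZ^2$, and put
$\HH_x=\HH_0(S_x)$. For each edge $e=xy$, join the two discs by a band, so
that the union has a smooth boundary $S_e$. The bands are disjoint. The band
of $e$ is attached along two arcs $L_{x,e}\subset S_x$ and
$L_{y,e}\subset S_y$, its {\em ports}. The circle $S_e$ consists of the
complementary arcs $L'_{x,e}$, $L'_{y,e}$ and the two {\em sides} of the
band. By the split property and type III, there is a unitary
\begin{equation}\label{ve}
\VV_e:\HH_0(S_e)\to\HH_x\otimes\HH_y,\qquad
\VV_e\,ab\,\VV_e^*=a\otimes b
\quad\big(a\in A(L'_{x,e}),\ b\in A(L'_{y,e})\big).
\end{equation}
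All choices are made in a translation invariant way, so they also make sense
on the torus $(\ZZ/N\ZZ)^2$.

Enlarge the ports slightly to arcs $\tilde L_{x,e}$ which are still
disjoint. An {\em enlarged side} is a side together with the two adjacent
pieces of the enlarged ports. We let its algebra act on $\HH_x\otimes\HH_y$
through $\VV_e$. By (\ref{ve}) and Haag duality, it acts by elements of
\begin{equation}\label{ports}
A(\tilde L_{x,e})\otimes A(\tilde L_{y,e}).
\end{equation}

For a subgraph $X$, let $\Sigma_X$ be the union of its discs and bands, with
the boundary orientation on $\partial\Sigma_X$. A set of vertices is
identified with its induced subgraph. For finite $X$, put
$\HH_X=\bigotimes_{x\in X}\HH_x$ and $\gA_X=\BB(\HH_X)$. For infinite $X$,
let $\gA_X$ be the C* inductive limit, and write $\gA=\gA_{\ZZ^2}$.

\stat{Lemma 1}{For finite $X$, the space $\HH_X$ carries commuting
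representations of $A$ on the components of $\partial\Sigma_X$. The action
of $A(I)$ depends only on the interval $I$, and it is supported on the
vertices whose discs or bands meet $I$.}

\proof Cover $\partial\Sigma_X$ by the enlarged sides and by arcs of the
circles $S_x$. Two arcs act on the same $\HH_x$, where the conditions of (G)
hold, or on different tensor factors. An enlarged side of $e$ and an arc at
an end of $e$ both lie in $S_e$, and so do the two enlarged sides of $e$.
For these pairs the conditions follow from (\ref{ve}). All other pairs
commute by (\ref{ports}). Hence (G) applies. The last statement holds
because $A(I)$ is generated by the algebras of short subintervals. \QED

We therefore regard $A(I)$ as a subalgebra of $\gA$. By (\ref{ports}), the
effect of adding an edge depends only on the representations on the circles
that contain its ports.

\stat{Lemma 2}{(i) If the ports of a new edge lie on two different circles,
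then $\HH_\lambda\otimes\HH_\nu$ becomes the representation
$\HH_{\lambda\nu}$ on the resulting circle. \\[1mm]
(ii) If they lie on the same circle, then $\HH_\nu$ becomes the
representation $\bigoplus_\lambda\HH_\lambda\otimes\HH_{\bar\lambda\nu}$ on
the two resulting circles, taken in either order.}

\proof Consider vacuum representations first. In case (i), map the two
circles onto $S_x$ and $S_y$ by diffeomorphisms which are the identity near
the enlarged ports. This identifies the new circle with $S_e$, and the claim
is the definition (\ref{ve}). In case (ii), we use (i) to present the given
circle as two vacuum circles joined by an auxiliary band, with one port of
the new edge on each. We then have two vacuum circles joined by two bands.
This is the annulus in (F), see App.~A.

A general representation is the vacuum representation composed with a DHR
endomorphism, which can be localized in any interval away from the enlarged
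ports. It then acts trivially on (\ref{ports}). So the new representation is
the one just found, composed with the same endomorphisms on the new circles
that contain their localization intervals. \QED

Each plaquette $p$ is surrounded by a boundary circle $S_p$, on which we fix
a parametrization. The intervals of $S_p$ generate a direct sum of algebras
$\BB(\HH_\lambda)$. Let $P_p$ be the projection onto the vacuum vector in
the summand $\BB(\HH_0)$. It acts on the four sites of $p$, and
$P_p\neq1$. By Lemma 1 these projections commute. We put
\begin{equation}\label{hnet}
H_{\rm net}=\sum_p(1-P_p),\qquad P_X=\prod_{p\subset X}P_p .
\end{equation}

\stat{Proposition 1}{Let $X$ be a finite connected subgraph of $\ZZ^2$.
\\[1mm]
(i) If all bounded faces of $X$ are plaquettes, then $P_X\HH_X$ is the
vacuum representation on the outer circle. \\[1mm]
(ii) If exactly one bounded face is not a plaquette, then
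$P_X\HH_X\cong\bigoplus_\lambda\HH_\lambda\otimes\HH_{\bar\lambda}$ as a
representation on the inner and outer circles. \\[1mm]
(iii) On a torus with $N\geq3$, the kernel of $H_{\rm net}$ has dimension
$n$.}

\proof Mark the faces that are not plaquettes. In (iii), mark one plaquette
$p_0$. We determine the range of the product of the unmarked $P_p$ as a
representation on the marked circles.

If there is an unmarked face, then some edge separates an unmarked face $p$
from a marked one. Delete this edge and mark the merged face. The graph
remains connected. By Lemma 2(ii), restoring the edge and applying $P_p$
turns $\HH_\nu$ into $\HH_\nu$. So the deletion does not change the answer,
and we may assume that all faces are marked.

In (i), the graph is now a tree, and Lemma 2(i) gives $\HH_0$. In (ii), it
is a tree with one more edge, and Lemma 2(ii) applies. In (iii), it is a
tree with two more edges and one face. The first edge divides the boundary
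circle and the second joins the two parts, which gives
$\bigoplus_\lambda\HH_{\lambda\bar\lambda}$. This contains the vacuum $n$
times, so $P_{p_0}$ has rank $n$ on it. \QED

Irreducibility and Haag duality of the vacuum representation now give:

\stat{Corollary 1}{Let $X$ be as in Prop.~1(i), with outer circle $S$, and
let $D$ be a finite set of vertices disjoint from $X$. \\[1mm]
(i) If $a\in\gA_X$ commutes with the algebras of all intervals of $S$, then
$P_XaP_X=\omega(a)P_X$ with a number $\omega(a)$. \\[1mm]
(ii) If $a\in\gA_{D\cup X}$ commutes with $A(J')$ for an interval
$J\subset S$, then $P_XaP_X=bP_X$ with $b\in\gA_D\otimes A(J)$.}

Part (i) applies when $X$ is a rectangle and $a$ is supported on its
interior vertices. Since $P_X\neq0$ decreases with $X$, it defines a locally
normal state $\omega$ on $\gA$. This is the only state with $\omega(P_p)=1$
for all $p$. Hence it is pure and translation invariant. We denote its GNS
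representation by $(\pi_0,\HH)$, and often omit the symbol $\pi_0$.

\section{Reconstruction of the sectors}

For infinite $X$ and a representation $\pi$ of $\gA$, we write $\pi(P_X)$
for the strong limit of the finite products. We call $\pi$ {\em finitely
excited} if $\pi(P_{D^c})\nearrow1$ as the rectangle $D$ increases to
$\ZZ^2$. For example, $\pi_0$ is finitely excited.

For a rectangle $D$, let $S_D$ be the boundary circle of $\Sigma_{D^c}$ that
surrounds $D$. Let $\NN_D\subset\gA$ be the von Neumann algebra generated by
$\gA_D$ and the algebras of the intervals of $S_D$. It commutes with
$P_{D^c}$, so that
\begin{equation}\label{md}
\pi(P_{D^c})\HH_\pi=\HH_D\otimes M_D(\pi)
\end{equation}
with a representation $M_D(\pi)$ of $A$ on $S_D$. A {\em slit} is an
infinite simple path of adjacent plaquettes in $D^c$, starting next to the
face that contains $D$.

\stat{Lemma 3}{(i) One has
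$\NN_D\cong\bigoplus_\lambda\BB(\HH_D\otimes\HH_\lambda)$. There is a
locally normal conditional expectation $\EE_D:\gA\to\NN_D$ such that, in
every representation,
\begin{equation}\label{ed}
P_{D^c}\,a\,P_{D^c}=\EE_D(a)\,P_{D^c},
\end{equation}
and $\EE_D(P_p)=1$ for $p\subset D^c$. \\[1mm]
(ii) For every slit there is an interval $J\subset S_D$ such that
$\EE_D(a)\in\gA_D\otimes A(J)$ whenever the support of $a$ contains no
vertex of the slit.}

\proof (i) Let $a$ be local, and $X=D_1\setminus D$ with a large rectangle
$D_1$. By Prop.~1(ii), $\NN_D$ has the stated form and acts faithfully on
$\HH_D\otimes P_X\HH_X$, where it is the commutant of the outer circle.
Since $a$ commutes with the outer circle, $P_XaP_X=\EE_D(a)P_X$ for a unique
$\EE_D(a)\in\NN_D$. Uniqueness shows that it does not depend on $D_1$, and
gives the remaining properties.

(ii) Delete from $X$ the edges crossed by the slit, from the inner face up
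to its first exit from $X$. The resulting graph $X_0$ is as in Prop.~1(i).
Its boundary consists of an interval $J\subset S_D$, the two banks of the
slit, and a part of the outer circle of $X$. So $a$ commutes with $A(J')$.
Apply Cor.~1(ii) and multiply by $P_X\leq P_{X_0}$. \QED

\stat{Proposition 2}{For every rectangle $D$, the functor $M_D$ is an
equivalence between the finitely excited representations of $\gA$ and the
representations of $A$. It takes $\pi_0$ to the vacuum representation.}

\proof For a unit vector $\xi\in\HH_D\otimes\HH_\lambda$, consider the state
$(\xi,\EE_D(\cdot)\xi)$. A state dominated by a multiple of it has the value
1 on all $P_p$ with $p\subset D^c$. By (\ref{ed}) it factors through
$\EE_D$, and so the two states coincide. Thus our state is pure. Its GNS
representation is finitely excited, and its image under $M_D$ contains
$\HH_\lambda$.

Conversely, let $\pi$ be irreducible with $M_D(\pi)\neq0$. Then (\ref{ed})
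shows that $M_D(\pi)$ is irreducible, and that $\pi$ has a vector state of
the above form. So there are exactly $n$ classes of irreducible
representations with $M_D(\pi)\neq0$, one for each $\lambda$. This set of
classes increases with $D$ and has constant cardinality. Hence it is
independent of $D$.

Every nonzero subrepresentation of a finitely excited representation has
$M_{D_1}\neq0$ for some $D_1$, and therefore has a pure vector state as
above. So every finitely excited representation is a direct sum of the $n$
irreducible ones. This proves the equivalence.

Finally, on $\NN_D$ the state $\omega$ is given by any unit vector in
$P_{D_1}\HH_{D_1}$, for large $D_1$. There the outer circle is in the vacuum
sector by Prop.~1(i), and hence so is $S_D$ by Prop.~1(ii). \QED

\stat{Lemma 4}{Let $\pi\neq0$ be finitely excited, and let $Y\subset\ZZ^2$
contain the vertices of a slit for $D$. Then there is a unitary
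$w:\HH\to\HH_\pi$ which intertwines the actions of $\gA_{Y^c}$ and satisfies
$wP_{D^c}w^*=\pi(P_{D^c})$.}

\proof Take $J$ from Lemma 3(ii). Since $\gA_D\otimes A(J)$ is a type III
factor, its actions on the spaces (\ref{md}) for $\pi_0$ and $\pi$ are
intertwined by a unitary $U$. By (\ref{ed}), the map
$a\xi\mapsto\pi(a)U\xi$, for $a\in\gA_{Y^c}$ and $\xi\in P_{D^c}\HH$,
defines a partial isometry $w_0$ intertwining $\gA_{Y^c}$.

An irreducible representation of $\gA$ restricts to a factor representation
of $\gA_{Y^c}$, because $\gA_Y$ and $\gA_{Y^c}$ together act irreducibly.
The existence of $w_0\neq0$, applied to each irreducible summand of $\pi$,
thus shows that $\pi$ and $\pi_0$ are quasi-equivalent factor
representations of $\gA_{Y^c}$.

Let $p$ be a plaquette of the slit. Then $1-w_0^*w_0$ and $1-w_0w_0^*$
dominate $1-P_p$ and $\pi(1-P_p)$, respectively. The latter are infinite
projections in the commutants of $\gA_{Y^c}$, since they commute with
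$\gA_x$ for any further site $x\in Y$. So the two complementary
subrepresentations are equivalent, and $w_0$ extends to a unitary. \QED

A {\em cone} $\Lambda$ is a plane sector of opening angle in $(0,2\pi)$. Let
$\RR(\Lambda)=\pi_0(\gA_\Lambda)''$, and let $\Lambda^+$ be the set of
points within distance 5 of $\Lambda$. The selection criterion \cite{BF,N}
for a representation $\pi$ is
\begin{equation}\label{crit}
\pi|_{\gA_{\Lambda^c}}\cong\pi_0|_{\gA_{\Lambda^c}}
\qquad\hbox{for every cone }\Lambda.
\end{equation}

\stat{Proposition 3}{(i) A nonzero representation satisfies (\ref{crit}) if
and only if it is finitely excited. \\[1mm]
(ii) For every cone, $\RR(\Lambda^c)'\subset\RR(\Lambda^+)$.}

\proof (i) Every cone contains a slit for a suitable $D$, so Lemma 4 gives
one implication. For the other we use the argument of \cite{BV}. Take two
cones so far apart that no plaquette meets both. By (\ref{crit}),
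$\pi(P_{\Lambda_i^c\setminus D})\nearrow1$ for $i=1,2$. The product of these
two projections is $\pi(P_{D^c})$.

(ii) Let $z\in\RR(\Lambda^c)'$, and let $D$ be a large square around the
apex. Then $S_D=J\cup J'$ with $A(J)\subset\gA_{\Lambda^+}$ and
$A(J')\subset\gA_{\Lambda^c}$. The compression of $z$ to
$P_{D^c}\HH=\HH_D\otimes\HH_0$ commutes with
$\gA_{D\setminus\Lambda}\otimes A(J')$. By Haag duality of $A$, it equals
$z_DP_{D^c}$ with $z_D\in\gA_{D\cap\Lambda}\otimes A(J)$ and
$\|z_D\|\leq\|z\|$. Since $P_{D^c}\nearrow1$, the operators
$z_D\in\gA_{\Lambda^+}$ converge weakly to $z$. \QED

Because $\Lambda^+$ lies in a translate of $\Lambda$, the usual construction
of the category of sectors applies \cite{BF,N,O}. We recall it. A cone is
{\em allowed} if its closed arc of directions misses a fixed small closed
arc around the downward direction. Let $\gB$ be the norm closure of the
union of the $\RR(\Lambda)$ over the allowed cones. A representation on
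$\HH$ is {\em localized} in $Y$ if it equals $\pi_0$ on $\gA_{Y^c}$.

A representation which satisfies (\ref{crit}) and is localized in an allowed
cone has the form $\rho\circ\pi_0$, with a unique endomorphism $\rho$ of
$\gB$ that is normal on the allowed cone algebras. These endomorphisms, and
their conjugates by unitaries of $\gB$, are the objects of $\Cat(\pi_0)$.
The morphisms are the intertwiners of the representations, which belong to
$\gB$. The tensor product is composition, and the braiding is
\begin{equation}\label{braid}
\eps(\rho,\sigma)=\sigma(w^*)\,u^*\,w\,\rho(u).
\end{equation}
Here $\Ad w\circ\rho$ and $\Ad u\circ\sigma$ are localized in well separated
allowed cones, the second to the right of the first. For $\Rep A$ we use the
same convention, with intervals in place of cones.

\stat{Theorem 1}{$\Cat(\pi_0)$ and $\Rep A$ are equivalent as braided C*
tensor categories.}

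\proof We restrict sectors to the boundary of a halfplane. Let $\ZZ^2_+$ be
the closed upper halfplane, $\ell$ the boundary line of $\Sigma_{\ZZ^2_+}$,
and $E=\pi_0(P_{\ZZ^2_+})$. The algebras $A(I)$, $I\subset\ell$, commute
with $E$ and form a copy of the net $A$ on the line.

A {\em wedge} is a set $W=\Lambda\cap\ZZ^2_+$, where all directions of the
cone $\Lambda$ point strictly upward. Let $\gB_0$ be the union of the
algebras $\RR(W)$. Since $\Lambda^+\setminus\ZZ^2_+$ is finite, Prop.~3(ii)
gives
\[
\RR(W^c)'\subset\RR(\Lambda^+\cap\ZZ^2_+)\subset\gB_0.
\]
So objects localized in wedges preserve $\gB_0$, and their intertwiners
belong to $\gB_0$.

Choose an interval $I_W\subset\ell$ such that the rest of $\ell$ is
supported outside $W$. Apply Cor.~1(ii) to large rectangles standing on
$\ell$, and pass to weak limits. This gives
\begin{equation}\label{bdy}
EaE=\EE(a)E,\qquad\EE(a)\in A(I_W)\qquad(a\in\RR(W)).
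\end{equation}
The element $\EE(a)$ is unique because $A(I_W)$ is a factor. The map $\EE$
is the identity on the algebras $A(I)$, and it is multiplicative on elements
that commute with $E$.

\medskip

Call an object $\rho$ {\em adapted} if it is localized in a wedge and
$\rho(E)=E$. Adapted objects are closed under composition. We claim that
every object is equivalent to an adapted one, localized in any given wedge
$W$ that contains a slit starting at $\ell$.

Let $D$ be a rectangle directly below $\ZZ^2_+$, so wide that $S_D$ contains
$I_W$ with a margin of several lattice units. By Lemma 4 we may assume that
the representation $\pi=\rho\circ\pi_0$ is localized in $W$ and that
$\pi(P_{D^c})=P_{D^c}$. Let $D_1\supset D$ be another such rectangle, and
$J_1$ the complement of $I_W$ in $S_{D_1}$. The algebra
$\gA_{D_1}\otimes A(J_1)$ is a type III factor in $\gA_{W^c}$, and it
commutes with $P_{D_1^c}$. By (\ref{ports}), it contains the product $q$ of
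the $P_p$ for which $p$ meets $D_1$ but not $D$. So it contains an isometry
$s$ with $ss^*=q$. From $P_{D^c}=qP_{D_1^c}$ we get
$P_{D_1^c}=s^*P_{D^c}s$ in every representation. Hence
$\pi(P_{D_1^c})=P_{D_1^c}$. Now let $D_1$ increase to the lower halfplane.
Since both representations are finitely excited, we obtain $\rho(E)=E$,
which proves the claim.

\medskip

For adapted $\rho$, let $\hat\rho$ be the restriction of $\EE\circ\rho$ to
the net on $\ell$. It is an endomorphism, because $\rho(a)$ commutes with
$E$ when $a$ does. Applying $\rho$ to (\ref{bdy}) gives
\begin{equation}\label{comm}
\EE\circ\rho=\hat\rho\circ\EE\quad\hbox{on }\gB_0.
\end{equation}
An intertwiner $t$ between adapted objects commutes with $E$, and we put
$\hat t=\EE(t)$. By (\ref{comm}), this is a strict tensor *-functor.

If $\rho$ is localized in $W$ and $D$ is as above, then $P_{D^c}$ is the
product of $E$ and of projections supported outside $W$. So
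$M_D(\rho\circ\pi_0)$ acts on $M_D(\pi_0)=\HH_0$. It is given by $\hat\rho$
on $S_D\cap\ell$, and by the identity outside $I_W$. Thus $\hat\rho$ is the
DHR endomorphism of the representation $M_D(\rho\circ\pi_0)$, and likewise
$\hat t=M_D(t)$. By Prop.~2 and the claim, our functor is fully faithful and
essentially surjective.

To compute (\ref{braid}) for adapted objects, take $w=1$, and let $u$ carry
$\sigma$ to an adapted object in a wedge far to the right. Then
$\EE(u^*\rho(u))=\hat u^*\hat\rho(\hat u)$ by (\ref{comm}), and $\hat u$
carries $\hat\sigma$ to the right of $\hat\rho$ on $\ell$. This is the
braiding of $\Rep A$. \QED

\section{Cutoff to finite spins}

Let $Q$ be a projection on $\HH_0$ of finite rank $d\geq2$. Let $Q_x$ be its
copy at the site $x$, and $Q_X=\prod_{x\in X}Q_x$. Since $\omega$ is locally
normal, the number
\[
\delta=\omega(1-Q_x)^{1/2}
\]
can be made arbitrarily small. We put
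\begin{equation}\label{hq}
h_p=1-Q_pP_pQ_p .
\end{equation}
These operators commute with every $Q_x$. Our spin Hamiltonian $H_Q$ is the
restriction of $\sum_ph_p$ to $\bigotimes_xQ\HH_x=\bigotimes_x\CC^d$. The
quasilocal algebra of the spins is denoted by $\gS$.

We first study $\sum_ph_p$ on the full infinite-dimensional sites. Let $p^r$
be the square of $(2r+1)^2$ plaquettes centered at $p$, and put
$\Pi_{p,r}=P_{p^{r+1}}$. By Cor.~1(i),
\begin{equation}\label{ltqo}
\Pi_{p,r}\,a\,\Pi_{p,r}=\omega(a)\,\Pi_{p,r}\qquad(a\in\gA_{p^r}).
\end{equation}

\stat{Lemma 5}{The operators $h_p^0=(1-\Pi_{p,0})\,h_p\,(1-\Pi_{p,0})$
satisfy
\[
h_p^0\geq\tfrac12(1-P_p),\qquad\|h_p-h_p^0\|\leq8\delta .
\]}

\proof For a positive operator $z$ and a projection $q$ one has
$qzq+(1-q)z(1-q)\geq z/2$. Hence
\[
h_p=Q_p(1-P_p)Q_p+(1-Q_p)\geq\tfrac12(1-P_p).
\]
The first claim follows because $\Pi_{p,0}\leq P_p$. By (\ref{ltqo}),
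$\|(1-Q_p)\Pi_{p,0}\|\leq2\delta$. Since
$h_p\Pi_{p,0}=(1+Q_pP_p)(1-Q_p)\Pi_{p,0}$, we get
$\|h_p\Pi_{p,0}\|\leq4\delta$, and this gives the second claim. \QED

On the torus of size $N$, consider for $0\leq s\leq1$
\[
H(s)=\sum_ph_p(s),\qquad h_p(s)=(1-s)h_p^0+sh_p .
\]
Let $P$ be the projection onto the kernel of $H_{\rm net}$, which has rank
$n$. Then $H(0)P=0$ and $H(0)\geq\frac12H_{\rm net}$. The terms of $H(s)$
have norm at most one and a fixed range. All constants below are therefore
independent of $Q$, $N$ and $s$.

A bounded family $(a_p)$ is {\em almost local} if $a_p$ has distance at most
$f(r)$ from $\gA_{p^r}$, where $f$ decreases faster than any power. Let
$\tau^s_t$ be the time evolution of $H(s)$. We use the following standard
consequences of the Lieb-Robinson bounds. They hold for bounded interactions
with sites of any dimension \cite{BMNS,NSY}.

\begin{itemize}
\item[(L1)] If $(a_p)$ is bounded and of finite range, and $\chi$ is bounded
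and decreases faster than any power, then
$\int\chi(t)\tau_t^s(a_p)\,dt$ is almost local.
\item[(L2)] A selfadjoint almost local family $G_p(s)$, norm continuous in
$s\in[0,1]$, generates a flow of automorphisms. These and their inverses
preserve almost locality. The flows, like the integrals in (L1), converge as
$N\to\infty$ to the corresponding objects on $\ZZ^2$.
\item[(L3)] There is a real function $\chi_1$ as in (L1) with the following
property. Put
$G_p(s)=\int\chi_1(t)\tau_t^s(h_p-h_p^0)\,dt$, and let
$\partial_sU=i\sum_pG_p(s)U$ with $U(0)=1$. As long as the lowest $n$
eigenvalues of $H(s)$ stay at distance at least $1/8$ from the rest of the
spectrum, their spectral projection is $P(s)=U(s)PU(s)^*$.
\end{itemize}

We write $\alpha_s$ for the limit of $\Ad U(s)^*$ on $\ZZ^2$, and
$\alpha=\alpha_1$. It commutes with translations.

\stat{Theorem 2}{If $\delta$ is sufficiently small, the following holds.
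\\[1mm]
(i) On every sufficiently large torus, the lowest $n$ eigenvalues of $H_Q$,
counted with multiplicity, lie in an interval of length $O(N^{-\infty})$.
The rest of the spectrum lies at least $1/4$ above them. \\[1mm]
(ii) As $N\to\infty$, all states supported in the span of these $n$
eigenvectors converge to the same pure state $\varphi$ of $\gS$. It
satisfies $\varphi(Q_XaQ_X)=\omega\circ\alpha(a)$ for finite $X$ and
$a\in\gA_X$. \\[1mm]
(iii) $\varphi$ is the only translation invariant ground state of $H_Q$ on
$\ZZ^2$. Its GNS Hamiltonian has the simple eigenvalue $0$ and no spectrum
in $(0,1/4)$.}

\proof Suppose that the gap condition of (L3) holds on $[0,s]$, and write
$U=U(s)$. We show that the gap at $s$ is then at least $1/4$.

Let $\chi_2$ be a real Schwartz function of integral one whose Fourier
transform is supported in $(-1/8,1/8)$. The operators
$k_p(s)=\int\chi_2(t)\tau_t^s(h_p(s))\,dt$ commute with $P(s)$, and their
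sum is $H(s)$. Hence
\[
U^*H(s)U=H(0)+\sum_pb_p,\qquad b_p=U^*k_p(s)U-k_p(0),\qquad[b_p,P]=0 .
\]
The family $(b_p)$ is almost local by (L1) and (L2). Duhamel's formula and
the Lieb-Robinson bound give
\[
\|\tau_t^s(h_p(s))-\tau_t^0(h_p(0))\|\leq C\delta(1+|t|)^3 .
\]
Moreover $(G_p/\delta)$ is almost local by Lemma 5, so that
\begin{equation}\label{small}
\|U^*a_pU-a_p\|\leq C\delta
\end{equation}
for each fixed almost local family. Thus $\|b_p\|\leq C\delta$. It follows
that there are selfadjoint $b_{p,r}\in\gA_{p^r}$ with
\[
\|b_p-b_{p,r}\|\leq\epsilon_r:=\min(C\delta,f(r)),
\]
where $f$ is monotone and decreases faster than any power. Put
$\epsilon_{-1}=C\delta$.

Fix $p$, let $R=\lfloor N/4\rfloor$, and abbreviate $\Pi_r=\Pi_{p,r}$. Put
$c_p=\omega(b_{p,R})$ and $b=b_p-c_p$. Then $\|b\|\leq3\epsilon_{-1}$, and
$\|bP\|=\|PbP\|\leq\epsilon_R$ by (\ref{ltqo}). For $r\leq R$ and
$a\in\gA_{p^r}$, (\ref{ltqo}) applied to $a^*a$ shows that
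$\|a\Pi_r\|=\|aP\|$. With $a=b_{p,r}-c_p$ we obtain
\[
\|b\,\Pi_r\|\leq3\epsilon_r\qquad(0\leq r\leq R).
\]
Let $b^{(r)}=(1-\Pi_r)b(1-\Pi_r)$ and $b^{(-1)}=0$. The difference
$b^{(r)}-b^{(r-1)}$ is supported by $1-\Pi_r$ and has norm at most
$6\epsilon_{r-1}$. Also $\|b-b^{(R)}\|\leq6\epsilon_R$. Therefore
\[
\pm b\leq6\sum_{r=0}^R\epsilon_{r-1}(1-\Pi_r)+6\epsilon_R .
\]
Now $1-\Pi_r$ is at most the sum of the $(2r+3)^2$ projections $1-P_{p'}$
with $p'\subset p^{r+1}$. Summing over $p$, and putting $c=\sum_pc_p$, we
find
\begin{equation}\label{rel}
\pm\big(U^*H(s)U-H(0)-c\big)\leq\eta H_{\rm net}+\kappa_N,
\end{equation}
where
\[
\eta=6\sum_{r\geq0}(2r+3)^2\epsilon_{r-1},\qquad\kappa_N=6N^2\epsilon_R .
\]
Here $\eta\to0$ as $\delta\to0$, and $\kappa_N=O(N^{-\infty})$. Choose
$\delta$ and $N$ such that $\eta+2\kappa_N\leq1/4$.

The operator $U^*H(s)U-c$ commutes with $P$. By (\ref{rel}), its spectrum
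lies in $[-\kappa_N,\kappa_N]$ on the range of $P$, and above
$\frac12-\eta-\kappa_N$ on the complement. So the gap is at least $1/4$. At
fixed $N$ the gap is continuous in $s$, and it is at least $1/2$ at $s=0$.
It can therefore never drop to $1/8$, and our conclusions hold at $s=1$.

\medskip

(i) Each $Q_x$ commutes with $H(1)=\sum_ph_p$, and hence with $P(1)$. So
$(1-Q_x)P(1)$ is a projection. By (\ref{small}) and (\ref{ltqo}), its norm
is
\[
\|U^*(1-Q_x)UP\|\leq\delta+C\delta<1
\]
for small $\delta$. Hence it vanishes. The range of $P(1)$ thus lies in the
Hilbert space of the spins. Since $H_Q$ is the restriction of $H(1)$ to this
invariant subspace, (i) follows.

(ii) For local $a$, (L2) and (\ref{ltqo}) give
\begin{equation}\label{lim}
\|P(1)aP(1)-\omega\circ\alpha(a)\,P(1)\|\to0\qquad(N\to\infty).
\end{equation}
In particular $\omega\circ\alpha(Q_x)=1$, so that $\omega\circ\alpha$ is
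given by a state $\varphi$ of $\gS$. It is pure because $\omega$ is pure.

(iii) Let $\xi$ be a lowest unit eigenvector of $H_Q$ on the torus, and let
$a\in\gS$ be local. By (i),
\[
(\xi,a^*[H_Q,a]\xi)\geq\tfrac14\big(\|a\xi\|^2-\|P(1)a\xi\|^2\big).
\]
By (\ref{lim}), this becomes
$\varphi(a^*[H_Q,a])\geq\frac14(\varphi(a^*a)-|\varphi(a)|^2)$ in the limit.
So $\varphi$ is a ground state with the stated gap.

Let $\varphi'$ be any translation invariant ground state, regarded as a
state of $\gA$ by compression with the $Q_X$. It minimizes the energy per
site \cite[Thm.~6.2.58]{BR}, so $\varphi'(h_p)\leq\varphi(h_p)$. By
(\ref{rel}),
\[
H(1)-c\geq\tfrac14\,UH_{\rm net}U^*-\kappa_N ,
\]
and $c/N^2\to\varphi(h_p)$ by (\ref{lim}). Evaluate this inequality in the
restriction of $\varphi'$ to an $N\times N$ square, viewed as a state on the
torus. Dividing by $N^2$ and letting $N\to\infty$, we get
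$\varphi'\circ\alpha^{-1}(1-P_p)=0$. Hence
$\varphi'\circ\alpha^{-1}=\omega$ and $\varphi'=\varphi$. \QED

\section{The anyons of the spin system}

We fix $Q$ as in Thm.~2. Write $\HH_0=\CC^d\otimes\ell^2$ in such a way that
$Q=1\otimes|0\rangle\langle0|$. Then $\omega\circ\alpha$ is the tensor
product of $\varphi$ with a pure product state of the auxiliary factors
$\ell^2$. Its GNS representation is
\[
\pi_1=\pi_0\circ\alpha=\pi_\varphi\otimes\pi_{\rm aux}
\quad\hbox{on}\quad\HH=\HH_\varphi\otimes\KK,
\]
where $\KK$ is an infinite tensor product of copies of $(\ell^2,|0\rangle)$.
The cone algebras of $\pi_1$ are
$\RR_1(\Lambda)=\RR_\varphi(\Lambda)\otimes\BB(\KK_\Lambda)$, where
$\RR_\varphi(\Lambda)=\pi_\varphi(\gS_\Lambda)''$.

The factor $\RR_\varphi(\Lambda)$ is properly infinite. Otherwise
$\varphi|_{\gS_\Lambda}$ would be quasi-equivalent to the trace, and would
agree with it asymptotically far out in the cone. By translation invariance
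$\varphi$ would be the trace, which is not pure.

Let $\Lambda^{\epsilon,t}$ be the cone obtained from $\Lambda$ by increasing
the half-angle by $\epsilon>0$ and moving the apex back along the axis by
$t\geq0$. It is understood that the opening angle remains less than $2\pi$.

\stat{Lemma 6}{There are unitaries $v_\pm\in\gA$ such that
\[
\alpha^{\pm1}(\gA_\Lambda)\subset v_\pm\,\gA_{\Lambda^{\epsilon,t}}\,v_\pm^*,
\qquad\|v_\pm-1\|\leq g(t),
\]
where $g(t)\to0$ as $t\to\infty$, and $g$ depends only on $\epsilon$ and the
angle of $\Lambda$.}

This is a version of the factorization property of \cite{NO}. A proof that
covers infinite-dimensional sites is given in App.~B.

\medskip

{\em Approximate Haag duality} \cite[Def.~1.1]{O} requires the following,
uniformly for cones of a given angle. For each $\epsilon$ there are $t_0$
and a unitary $u$ with
$\RR_\varphi(\Lambda^c)'\subset u\,\RR_\varphi(\Lambda^{\epsilon,t_0})\,u^*$.
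For each $\epsilon'>\epsilon$, this $u$ is approximated in norm by unitaries
of $\RR_\varphi(\Lambda^{\epsilon',t})$ as $t\to\infty$. For a pure gapped
ground state with this property, Ogata \cite{O} shows that the construction
recalled before Thm.~1 gives a braided C* tensor category
$\Cat(\pi_\varphi)$. The only change is that the braiding is the norm limit
of (\ref{braid}) as the two cones recede to infinity.

\stat{Theorem 3}{The ground state $\varphi$ satisfies approximate Haag
duality, and $\Cat(\pi_\varphi)$ is equivalent to $\Rep A$ as a braided C*
tensor category.}

\proof Apply Lemma 6 to the complement of $\Lambda^{\epsilon,t}$, take
commutants, and use Prop.~3(ii) and Lemma 6 again. For large $t$ this gives
unitaries $v,v'$, which tend to 1 as $t\to\infty$, such that
\[
v\,\RR_1(\Lambda^c)'\,v^*\subset\RR\big((\Lambda^{\epsilon,t})^c\big)'
\subset\RR(\Lambda^{\epsilon,2t})
\subset v'\,\RR_1(\Lambda^{2\epsilon,3t})\,v'^* .
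\]
Take partial expectation values in the product vector of $\KK$ and rename
the parameters. We find that the unit ball of $\RR_\varphi(\Lambda^c)'$ lies
within a distance $\gamma(t)\to0$ of $\RR_\varphi(\Lambda^{\epsilon,t})$,
uniformly for cones of a given angle.

The algebra $\RR_\varphi(\Lambda^c)'$ is injective. By Christensen's theorem
\cite[Thm.~4.3]{Ch}, a near inclusion of an injective von Neumann algebra in
another von Neumann algebra, with constant less than $1/100$, is turned into
an inclusion by a unitary in the algebra that the two generate. For large
$t_0$ this gives the required $u$, and
$u\in\RR_\varphi((\Lambda^{\epsilon,t_0})^c)'$. The near inclusion for the
cone $\Lambda^{\epsilon,t_0}$, followed by polar decomposition, gives the
approximating unitaries. This proves approximate Haag duality.

\medskip

By Thm.~1, it remains to compare $\Cat(\pi_\varphi)$ with $\Cat(\pi_0)$. By
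Lemma 6, the allowed cone algebras of $\pi_0$ and of $\pi_1$ generate the
same algebra $\gB$, and normality on one family is equivalent to normality
on the other. For an object $\rho$ of $\Cat(\pi_\varphi)$, let
$F\rho=\rho\otimes\id$. On an allowed algebra $\RR_1(\Lambda)$, this is
implemented by $u^*\otimes1\in\gB$, where $u$ carries $\rho$ to an allowed
cone disjoint from $\Lambda$. So $F\rho$ is an endomorphism of $\gB$, normal
on the allowed cone algebras, and $F(\rho\sigma)=F\rho\,F\sigma$.

Given a cone $\Lambda$, define the narrower cone $\Lambda_t$ by
$\Lambda_t^c=(\Lambda^c)^{\epsilon,t}$. Lemma 6 gives a quasilocal unitary
$v_t$ with
$\pi_0(\gA_{\Lambda^c})\subset v_t\,\pi_1(\gA_{\Lambda_t^c})\,v_t^*$. If
$u_t$ carries $\rho$ into $\Lambda_t$, then
\begin{equation}\label{transp}
u_t'=v_t\,(u_t\otimes1)\,F\rho(v_t^*)
\end{equation}
carries $F\rho$ into $\Lambda$ with respect to $\pi_0$. It belongs to $\gB$
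if $\Lambda$ is allowed. Hence $F\rho$ is an object of $\Cat(\pi_0)$. With
$Fz=z\otimes1$ on morphisms, $F$ is a strict tensor *-functor. It is fully
faithful because $\pi_{\rm aux}$ is irreducible.

Moreover $\|u_t'-u_t\otimes1\|\to0$ as $t\to\infty$. Insert transporters of
the form (\ref{transp}) for two objects into (\ref{braid}), and let
$t\to\infty$. This gives
$\eps(F\rho,F\sigma)=\eps(\rho,\sigma)\otimes1$.

Finally, let $\sigma$ be any object of $\Cat(\pi_0)$. The formula
(\ref{transp}), with the roles of $\pi_0$ and $\pi_1$ exchanged, shows that
$\pi=\sigma\circ\pi_1$ satisfies (\ref{crit}) with respect to $\pi_1$. As in
Prop.~3(i), it follows that $\prod_{x\notin D}\pi(Q_x)\nearrow1$. So the
auxiliary factors are represented by a multiple of $\pi_{\rm aux}$, and
$\pi\cong\pi'\otimes\pi_{\rm aux}$ with a representation $\pi'$ of $\gS$.

On the complement of every cone, and hence also on every cone, $\pi'$ is
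quasi-equivalent to $\pi_\varphi$. The commutants of $\gS_{\Lambda^c}$ in
both representations contain a copy of $\RR_\varphi(\Lambda)$, and are thus
properly infinite. So the two restrictions are unitarily equivalent.
Therefore $\pi'$ defines an object $\rho$ of $\Cat(\pi_\varphi)$, and
$F\rho\cong\sigma$. \QED

The mirror image of $H_Q$ realizes the reversed braiding. Thms.~2 and 3
apply to the nets of $SU(m)$ at every level \cite{Wa,X} and to the nets of
positive definite even lattices \cite{DX}. By \cite{OA}, every simple
unitary strongly rational vertex operator algebra generates a completely
rational net, whose finite-index sectors form the category of its modules.
We obtain:

\stat{Corollary 2}{The modular tensor category of every simple unitary
strongly rational vertex operator algebra is the category of finite direct
sums of irreducible anyons of a gapped translation invariant spin
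Hamiltonian on $\ZZ^2$. This includes all WZW categories at positive integer
level, in particular the semion and Fibonacci categories.}

\section{Conclusion}

We have passed from a chiral conformal net to a gapped two-dimensional spin
system in two steps. The split isomorphism places the algebra (\ref{bplus})
on an edge of the lattice. This gives a commuting projector model whose
boundary net, in the sense of (\ref{bdy}), is the given net, and whose bulk
sectors are obtained from those of the boundary. A cutoff to finitely many
states per site then preserves the gap, the degeneracy on the torus and the
braided category of sectors.

The boundary net is exact only before the cutoff, and we have not determined
the edge spectrum of the spin system. We have also not estimated the
dimension $d$, so the result says nothing about particular Hamiltonians
proposed in the physics literature. Whether every unitary modular tensor
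category is realized by a gapped spin system remains open. By Thm.~3, this
would follow from the conjecture that every such category comes from a
conformal net.

\appendix

\section{Bands and Connes fusion}

We verify the identification used in Lemma 2(ii). For an edge $e=xy$, choose
intervals in the interiors of the two ports, and identify them with one
interval $K_e$ by an orientation reversing diffeomorphism. Identify the
boundary of the two discs glued along $K_e$ with $S_e$, by a diffeomorphism
which is the identity on $L'_{x,e}\cup L'_{y,e}$. By (F), we may then regard
(\ref{ve}) as a unitary
\[
\VV_e:\HH_x\boxtimes_{A(K_e)}\HH_y\to\HH_x\otimes\HH_y .
\]
It intertwines the actions of the enlarged sides, and those of the
commutants of the two port algebras.

Now let $M$ and $M'$ be the vacuum representations on two circles joined by
two bands $e$ and $f$. By the split property and type III, there is a
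unitary $u:M\to\HH_0\otimes\HH_0$ which takes the algebras of the two
enlarged ports to their actions on the two tensor factors. Choose $u'$ for
$M'$ in the same way. Up to the order of the tensor factors,
\[
(u\otimes u')^*\,(\VV_e\otimes\VV_f)\,(u\boxtimes u'):\;
M\boxtimes_{A(K_e)\otimes A(K_f)}M'\to M\otimes M'
\]
is a unitary. It intertwines the four enlarged sides, because on both spaces
their actions are determined by the algebras of the enlarged ports. The
algebras of the remaining arcs commute with the port algebras. So $u$ and
$u'$ take them into the tensor products of the commutants of the port
algebras, and they are intertwined as well. These intervals cover both
boundary circles. By (G), $M\otimes M'$ is equivalent to the fusion in (F).

\section{The spectral flow and cones}

We prove Lemma 6. Put $\Lambda_1=\Lambda^{\epsilon,t}$. Let $r_p$ and $r_p'$
be the distances of the center of $p$ from $\Lambda$ and from $\Lambda_1^c$,
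and $|p|$ its distance from the apex of $\Lambda$. Then
\begin{equation}\label{dist}
r_p+r_p'\geq c\,(|p|+t)
\end{equation}
with $c>0$ depending only on the angles. Let $Y$ be the set of vertices that
are closer to $\Lambda$ than to $\Lambda_1^c$, with ties assigned so that
$\Lambda\subset Y\subset\Lambda_1$. All local approximations below are made
by partial expectation values in a product state. They preserve
selfadjointness and continuity in $s$.

Let $G_p'(s)$ be the approximation of $G_p(s)$ in the largest square $p^r$
contained in $Y$ or in $Y^c$, or zero if there is no such square. This
family is almost local, and its flow $\alpha_s'$ preserves $\gA_Y$. The flow
$\beta_s=\alpha_s\circ{\alpha_s'}^{-1}$ is generated by the almost local
family $\alpha_s(G_p-G_p')$, whose norms decrease faster than any power of
$|r_p-r_p'|$.

If $\min(r_p,r_p')\geq|r_p-r_p'|$, replace the term at $p$ by its
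approximation in the largest square contained in
$\Lambda_1\setminus\Lambda$. If the inequality fails, or there is no such
square, replace it by zero. In each case the error decreases faster than any
power of $r_p+r_p'$. By (\ref{dist}), the sum of the norms of the errors is
bounded by a function $g(t)\to0$.

The new family generates a flow $\beta_s'$ which acts trivially on
$\gA_\Lambda$ and preserves $\gA_{\Lambda_1}$. The two generators differ by
an element of $\gA$ of norm at most $g(t)$. So the Dyson series gives
$\beta_1=\Ad v_+\circ\beta_1'$ with a unitary $v_+\in\gA$ and
$\|v_+-1\|\leq g(t)$. Hence
\[
\alpha=\Ad v_+\circ\beta_1'\circ\alpha_1',\qquad
\alpha^{-1}=\Ad v_-\circ(\beta_1'\circ\alpha_1')^{-1},
\]
where $v_-=(\beta_1'\circ\alpha_1')^{-1}(v_+^*)$. Both
$\beta_1'\circ\alpha_1'$ and its inverse map $\gA_\Lambda$ into
$\gA_{\Lambda_1}$. This proves the lemma.

\end{document}
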